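\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}{Claim}[theorem]
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathcal N}

\title{Tur\'an densities of daisies and subcubes\\ up to a polynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The daisy $\D_r(s,t)$ is obtained from the complete $s$-uniform hypergraph on $t$ vertices by adding the same $r-s$ new vertices to every edge. Let $\tau(s,t)=1-\lim_{r\to\infty}\pi(\D_r(s,t))$, where $\pi$ denotes the Tur\'an density. Peji\'c recently proved that $\tau(s,t)=O_s(t^{-(s-1)})$, with a constant that exceeds the one in de~Caen's lower bound by a factor exponential in $s$. We remove this exponential gap for all $2\leq s\leq t-2$ by showing that
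\[
 \tau(s,t)=O\left(s(t-s)\binom ts^{-1}\right)
\]
with an absolute implicit constant. This is best possible up to a factor of order $\min\{s,t-s\}^2$. We also show that the leading constant $\lim_{t\to\infty}t^{s-1}\tau(s,t)$ exists, as asked by Peji\'c, and that it equals $s!$ up to a factor $O(s)$.

As an application, we find a set of density $O(d^22^{-d})$ in the hypercube that meets every $d$-dimensional subcube. The best previous bound was $2^{-d/2+o(d)}$. Our bound is optimal up to a polynomial factor and answers a question of Ellis, Ivan and Leader.
\end{abstract}

\section{Introduction}

We write $[n]=\{1,\ldots,n\}$, and $\binom Xk$ for the family of $k$-element subsets of $X$. An \emph{$r$-graph} is a hypergraph all of whose edges have size $r$, and $K_n^{(r)}$ is the one with edge set $\binom{[n]}r$. For an $r$-graph $\mathcal H$, let $\ex(n,\mathcal H)$ be the maximum size of a subfamily of $\binom{[n]}r$ containing no copy of $\mathcal H$. By averaging, $\ex(n,\mathcal H)/\binom nr$ does not increase with $n$. Its limit $\pi(\mathcal H)$ is the \emph{Tur\'an density} of $\mathcal H$. Implicit constants are absolute unless a subscript indicates otherwise.

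\paragraph{Daisies.}
Let $r,t\geq s\geq2$. Given disjoint sets $S$ and $T$ of sizes $r-s$ and $t$, the $r$-graph with edges $S\cup X$, where $X\in\binom Ts$, is the \emph{daisy} $\D_r(s,t)$ with \emph{stem} $S$. Passing to the link of a vertex shows that $\pi(\D_r(s,t))$ does not increase with $r$, so we may define
\[
 \tau(s,t)=1-\lim_{r\to\infty}\pi(\D_r(s,t)).
\]
Daisies were introduced by Bollob\'as, Leader and Malvenuto~\cite{BLM}, who conjectured, as did Bukh, that $\tau(s,t)$ always equals one. This is true for $t\leq s+1$, see for example~\cite{Alon,PYZ}. However, Ellis, Ivan and Leader~\cite{EIL} used bases of vector spaces over finite fields to show that $\tau(2,4)<1$ and that $\tau(2,t)=(1+o(1))/t$. Feng~\cite{Feng} recently improved their bound on $\tau(2,4)$ by restricting the determinants of the bases.

For general $s$, a theorem of de~Caen~\cite{dC} gives
\begin{equation}\label{eq:decaen}
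 \tau(s,t)\geq1-\pi(K_t^{(s)})\geq\binom{t-1}{s-1}^{-1}=\frac ts\binom ts^{-1}.
\end{equation}
Peji\'c~\cite{Pej} showed that this has the right order in $t$ when $s$ is fixed. Replacing bases by spanning sets, he proved that $\tau(s,t)\leq1/(q^{s-2}(q-1))$ for every prime power $q$ with $t>(s-1)(q+1)$. Thus, as $t\to\infty$,
\begin{equation}\label{eq:old}
 (s-1)!-o(1)\leq t^{s-1}\tau(s,t)\leq(s-1)^{s-1}+o(1).
\end{equation}
The two sides of~\eqref{eq:old} differ by a factor of $e^{s-o(s)}$. The known bounds are also exponentially far apart when $t$ is a fixed multiple of $s$. Peji\'c posed the following problem.

\begin{problem}\label{problem:constant}
Does $t^{s-1}\tau(s,t)$ converge as $t\to\infty$, and if so, what is the limit?
\end{problem}

Our main result determines $\tau(s,t)$ up to a polynomial factor in the entire nontrivial range.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all integers $2\leq s\leq t-2$ and with $m=\min\{s,t-s\}$,
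\[
 \frac tm\binom ts^{-1}\leq\tau(s,t)\leq Cmt\binom ts^{-1}.
\]
\end{theorem}

The lower bound is~\eqref{eq:decaen} combined with a symmetry, and our contribution is the upper bound. The ratio between them is $Cm^2$, and in particular $\tau(s,t)=\binom ts^{-1+o(1)}$ whenever $m\to\infty$. By monotonicity, the upper bound applies to $1-\pi(\D_r(s,t))$ for every $r\geq s$. For comparison, in the case of an empty stem, Sidorenko~\cite{Sid} and Liu and Pikhurko~\cite{LP} used a construction of Frankl and R\"odl~\cite{FR} to bound $1-\pi(K_t^{(s)})$ by $O\bigl((t-s)\log\binom ts\big/\binom ts\bigr)$. For $s\leq t/2$, our bound is at least as strong up to a constant factor, and it allows stems of any size.

We also answer the first part of Problem~\ref{problem:constant}, and the second part up to a factor $O(s^2)$.

\begin{theorem}\label{theorem:constant}
For every $s\geq2$, the limit $c_s=\lim_{t\to\infty}t^{s-1}\tau(s,t)$ exists and satisfies
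\[
 c_s=\inf_{t\geq s}\,(t-1)^{s-1}\tau(s,t)
 \qquad\text{and}\qquad
 (s-1)!\leq c_s\leq Cs\cdot s!,
\]
where $C$ is the constant from Theorem~\ref{main}. Moreover, $c_s<(s-1)^{s-1}$ for every $s\geq7$.
\end{theorem}

\paragraph{Hypercubes.}
Identify the vertices of the hypercube $Q_n$ with the subsets of $[n]$. A \emph{$d$-dimensional subcube} is a family $\{S\cup X:X\subseteq T\}$ with $S\cap T=\emptyset$ and $|T|=d$. Let $\gamma_d$ be the limit, as $n\to\infty$, of the smallest proportion of vertices of $Q_n$ in a set that meets every such subcube. Define $\rho_d$ in the same way for sets of edges that contain an edge of every such subcube. Both limits exist by averaging, which also gives $\rho_d\geq1/(d2^{d-1})$.

Alon, Krech and Szab\'o~\cite{AKS} showed that $\gamma_d\geq\log_2(d+2)/2^{d+2}$. Ellis, Ivan and Leader~\cite{EIL} refuted the conjecture that $\gamma_d=1/(d+1)$ by proving that $\gamma_d=O(2^{-d/8})$, and they raised the following question.

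\begin{problem}\label{problem:cube}
At what exponential rate does $\gamma_d$ tend to zero?
\end{problem}

The best upper bound that we are aware of is $\gamma_d\leq2^{-d/2+O(\log d)}$, due to Alon~\cite{Alon}. Our construction solves Problem~\ref{problem:cube}, together with its edge version.

\begin{theorem}\label{theorem:cube}
We have $\gamma_d=O(d^22^{-d})$ and $\rho_d=O(d^22^{-d})$. Consequently,
\[
 \lim_{d\to\infty}\gamma_d^{1/d}=\lim_{d\to\infty}\rho_d^{1/d}=\frac12.
\]
\end{theorem}

\paragraph{Organisation.}
Section~\ref{section:auxiliary} contains two general facts about $\tau(s,t)$, and Section~\ref{section:traces} contains a counting lemma for binary vectors. Theorems~\ref{main} and~\ref{theorem:constant} are proved in Sections~\ref{section:main} and~\ref{section:constant}, and Theorem~\ref{theorem:cube} in Section~\ref{section:cube}. Section~\ref{section:remarks} discusses what remains open.

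\section{Daisies}

It is convenient to work with non-edges. We call $\N\subseteq\binom{[n]}r$ an \emph{$(s,t)$-cover} if it contains an edge of every copy of $\D_r(s,t)$ in $K_n^{(r)}$, and we call $|\N|/\binom nr$ its \emph{density}. The minimum density of an $(s,t)$-cover is $1-\ex(n,\D_r(s,t))/\binom nr$. It tends to $\tau(s,t)$ as first $n\to\infty$ and then $r\to\infty$. By the two monotonicity properties above, it is at most $\tau(s,t)$ for all $n\geq r\geq s$.

As in~\cite{EIL,Alon,Pej}, we assign a vector to each vertex. In those papers, the cover consists of the $r$-sets whose vectors are dependent or fail to span. We use the vectors mainly for another purpose, namely to colour the $r$-sets. The colour of a set is the \emph{trace} of its span on a fixed subspace whose dimension does not depend on $r$ or $n$. The cover is then essentially a random union of colour classes. Choosing from a bounded structure at random and applying a union bound is an idea that appears in~\cite{FR} and in Peji\'c's work on hypergraph powers~\cite{Pej}. The point here is to make it work for stems of unbounded size.

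Two properties of the traces make this possible. First, the set of traces on a daisy is determined by a small system of linear relations, so only $2^{O(st)}$ such sets occur. Second, over $\F_2$, most edges of a daisy have different traces unless some of its edges are degenerate. Degenerate $r$-sets are rare, so we can afford to select their traces with a much higher probability. Selecting a typical trace with probability of order $st/\binom ts$ is then enough to meet every daisy.

\subsection{Auxiliary results}\label{section:auxiliary}

The first lemma is a standard symmetry.

\begin{lemma}\label{lemma:symmetry}
If $2\leq s\leq t-2$, then $\tau(s,t)=\tau(t-s,t)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma:symmetry}]
Let $r\geq s$ and $n\geq r+t-s$. The complements in $[n]$ of the sets $S\cup X$ with $X\in\binom Ts$ form a copy of $\D_{n-r}(t-s,t)$ with stem $[n]\setminus(S\cup T)$. Hence complementing the members of a $(t-s,t)$-cover in $\binom{[n]}{n-r}$ gives an $(s,t)$-cover in $\binom{[n]}r$ of the same density. It follows that $\tau(s,t)\leq\tau(t-s,t)$. The reverse inequality is obtained by exchanging $s$ and $t-s$.
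\end{proof}

The second lemma is obtained by intersecting an arbitrary cover with the one constructed by Peji\'c~\cite{Pej}. As $\tau(s,s)=1$, his bound is the case $t_0=s$.

\begin{lemma}\label{lemma:scaling}
Let $t_0\geq s\geq2$, let $q$ be a prime power, and let $t>(t_0-1)(q+1)$. Then
\[
 \tau(s,t)\leq\frac{\tau(s,t_0)}{q^{s-2}(q-1)}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma:scaling}]
Let $\N_0\subseteq\binom{[n]}r$ be an $(s,t_0)$-cover of density at most $\tau(s,t_0)$. Choose $v_1,\ldots,v_n\in\F_q^{r-s+2}$ independently and uniformly, and let $\N$ consist of those $A\in\N_0$ whose vectors lie in a common hyperplane. There are fewer than $q^{r-s+2}/(q-1)$ hyperplanes, and each contains the vectors of $A$ with probability $q^{-r}$. So for some choice of the vectors, $|\N|\leq|\N_0|/(q^{s-2}(q-1))$.

Let $S$ and $T$ be disjoint sets of sizes $r-s$ and $t$. The vectors of $S$ lie in a subspace of codimension two, and the $q+1$ hyperplanes containing this subspace cover the whole space. One of them therefore contains the vectors of a set $T_0\in\binom T{t_0}$. Since $\N_0$ is an $(s,t_0)$-cover, $S\cup X\in\N_0$ for some $X\in\binom{T_0}s$, and then $S\cup X\in\N$. Thus $\N$ is an $(s,t)$-cover.
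\end{proof}

\subsection{Counting traces}\label{section:traces}

In this section, $(u_x)_{x\in T}$ is a family of not necessarily distinct vectors in a finite-dimensional space $U$ over $\F_2$. For $X\subseteq T$, we write $U_X=\operatorname{span}\{u_x:x\in X\}$. We call $X$ \emph{independent} if $\dim U_X=|X|$, and \emph{dependent} otherwise.

\begin{lemma}\label{lemma:traces}
There is an absolute constant $s_0\geq2$ such that the following holds whenever $s\geq s_0$ and $t=|T|$ satisfies $2s\leq t\leq s^4$. Let $F\subseteq U$ be a subspace of codimension $\kappa$ such that $U_X+F=U$ for every $X\in\binom Ts$. Let $\mathcal Y=\{U_X\cap F:X\in\binom Ts\}$, and put $j(Y)=s-\kappa-\dim Y$ for $Y\in\mathcal Y$. Then
\[
 \sum_{Y\in\mathcal Y}2^{7sj(Y)}\geq\frac12\binom ts.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma:traces}]
Denote the sum by $W$. For $X\in\binom Ts$, the assumption $U_X+F=U$ gives
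\begin{equation}\label{eq:j}
 j(U_X\cap F)=s-\dim U_X\geq0.
\end{equation}
We first bound $\kappa$ by Plotkin's averaging argument, which was applied to daisies by Alon~\cite{Alon}. Each of the $2^\kappa-1$ hyperplanes of $U$ containing $F$ contains $u_x$ for at most $s-1\leq t/2-1$ indices $x$. If $\kappa\geq1$, then every vector of $U$ lies in at least $2^{\kappa-1}-1$ of these hyperplanes. Hence $t(2^{\kappa-1}-1)\leq(2^\kappa-1)(t/2-1)$, that is, $2^\kappa\leq t/2+1$. In all cases, $2^\kappa\leq t$.

Let $\ell=\lfloor s/(3\log_2t)\rfloor$. Since $\kappa\leq\log_2t\leq4\log_2s$, we can choose $s_0$ so large that
\begin{equation}\label{eq:large}
 t^{2\kappa+2}\leq2^{\ell-2}.
\end{equation}
In particular, $\kappa+1\leq\ell\leq s/3$ and $t^{\kappa+1}\leq2^s$.

\begin{claim}\label{claim:dependent}
At most $2^{-s}W$ sets in $\binom Ts$ are dependent.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:dependent}]
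For a dependent $s$-set $X$, let $\overline X=\{x\in T:u_x\in U_X\}$, and choose $X^*\in\binom{\overline X}s$ with $\dim U_{X^*}$ as small as possible. Put $Y(X)=U_{X^*}\cap F$ and $j=j(Y(X))$. By~\eqref{eq:j}, $j=s-\dim U_{X^*}\geq1$. We show that
\begin{equation}\label{eq:closure}
 |\overline X|\leq3^{j+1}s.
\end{equation}
If $j\geq s-1$, this follows from $t\leq s^4\leq3^ss$. Suppose that $j\leq s-2$ and that~\eqref{eq:closure} fails. In a binary space of dimension $k\geq2$, every vector lies in a proportion at least $(2^{k-1}-1)/(2^k-1)\geq1/3$ of the hyperplanes. So some hyperplane contains at least a third of any given list of vectors. Starting from $U_X$, we pass to such a hyperplane as long as the dimension is at least $s-j$. After at most $j+1$ steps, we reach a subspace of $U_X$ of dimension $s-j-1$ that contains $u_x$ for more than $s$ indices $x$. This contradicts the choice of $X^*$.

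Now fix $Y\in\mathcal Y$ with $j=j(Y)\geq1$, and consider the dependent $s$-sets $X$ with $Y(X)=Y$. We have $Y\subseteq U_X$ and $\dim U_X-\dim Y\leq j+\kappa$. Thus $U_X$ is spanned by $Y$ and $j+\kappa$ of the vectors $u_x$, with repetitions allowed. This leaves at most $t^{j+\kappa}\leq t^{(\kappa+1)j}\leq2^{sj}$ possibilities for $U_X$. The space $U_X$ determines $\overline X$, and by~\eqref{eq:closure}, the number of $s$-subsets of $\overline X$ is at most $(3^{j+1}e)^s\leq2^{5sj}$. So there are at most $2^{6sj}\leq2^{-s}2^{7sj}$ such sets $X$. Summing over $Y$ proves the claim.
\end{proof}

We may assume that $W\leq\binom ts$. Then, by Claim~\ref{claim:dependent}, a proportion at most $2^{-s}$ of the $s$-sets are dependent. Let $w=s+\kappa+1$, and note that $w\leq t-\ell$. Call $X\in\binom Ts$ \emph{good} if
\begin{enumerate}[(a)]
\item every set in $\binom Tw$ containing $X$ is independent, and
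\item for every hyperplane $H\supseteq F$ of $U$, more than $\kappa$ indices $x\in X$ satisfy $u_x\notin H$.
\end{enumerate}

\begin{claim}\label{claim:good}
At least half of the sets in $\binom Ts$ are good.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:good}]
A set of size $g\leq2\ell$ lies in a proportion $\binom sg/\binom tg\geq t^{-2\ell}>2^{-s}$ of the $s$-sets, so it is independent. Call a nonempty set $B\subseteq T$ \emph{null} if $\sum_{x\in B}u_x=0$. The symmetric difference of two distinct null sets is null, and so it has more than $2\ell$ elements.

Let $s<i\leq w$. By the last observation, every $(i-\ell)$-set lies in at most one null $i$-set, while it lies in $\binom{t-i+\ell}\ell\geq\binom{2\ell}\ell\geq2^\ell$ sets of size $i$ in total. Hence a proportion at most $2^{-\ell}$ of the $i$-sets are null.

A dependent $w$-set contains a dependent $s$-set or a null set of size larger than $s$. A $w$-set has at most $(w+1)^{\kappa+1}\leq t^{\kappa+1}$ subsets of size at least $s$. By the union bound, a proportion at most $t^{\kappa+1}2^{-\ell}$ of the $w$-sets are therefore dependent. Every $s$-set lies in at most $t^{\kappa+1}$ sets of size $w$. So, by the union bound and~\eqref{eq:large}, the proportion of $s$-sets violating~(a) is at most $t^{2\kappa+2}2^{-\ell}\leq1/4$.

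Suppose that $X$ violates~(b) for $H$, and let $T_H=\{x\in T:u_x\in H\}$. Then $|X\setminus T_H|\leq\kappa$ and $|T_H|<|X|$, so $1\leq|X\triangle T_H|\leq2\kappa$. There are fewer than $t$ choices for $H$. Hence at most $t^{2\kappa+1}\leq2^{s-2}\leq\frac14\binom ts$ sets violate~(b).
\end{proof}

\begin{claim}\label{claim:injective}
If $X$ is good and $X'\in\binom Ts$ satisfies $U_X\cap F=U_{X'}\cap F$, then $X'=X$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:injective}]
Let $Y=U_X\cap F$. As $X$ is independent, $\dim Y=s-\kappa$. Since $Y\subseteq U_X\cap U_{X'}$, we have $\dim U_{X\cup X'}\leq s+\kappa<w$. By~(a), this forces $|X\cup X'|\leq s+\kappa$, and then $X\cup X'$ is independent. Consequently, $Y\subseteq U_X\cap U_{X'}=U_{X\cap X'}$.

Moreover, $|X\setminus X'|\leq\kappa$, so by~(b) no hyperplane contains both $F$ and $U_{X\cap X'}$. Thus $U_{X\cap X'}+F=U$, and
\[
 s-\kappa=\dim Y\leq\dim(U_{X\cap X'}\cap F)=|X\cap X'|-\kappa.
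\]
This gives $X'=X$.
\end{proof}

By~\eqref{eq:j} and Claims~\ref{claim:good} and~\ref{claim:injective}, we have $W\geq|\mathcal Y|\geq\frac12\binom ts$.
\end{proof}

\subsection{Proof of \texorpdfstring{Theorem~\ref{main}}{Theorem 2}}\label{section:main}

The next proposition contains the construction. With the hypercube in mind, we treat an interval of values of $s$ at once.

\begin{proposition}\label{proposition:construction}
Let $a,b,t,r,n$ be integers with $s_0\leq a\leq b$, $2b\leq t\leq a^4$ and $n\geq r\geq t$. There is a family $\N\subseteq\binom{[n]}r$ of density at most $400\,bt\binom ta^{-1}$ that is an $(s,t)$-cover for every $s$ with $a\leq s\leq b$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{proposition:construction}]
Let $V=\F_2^{r+8b}$, and fix a subspace $R\subseteq V$ of dimension $t+8b$. Given vectors $v_1,\ldots,v_n\in V$ and a set $A\subseteq[n]$, put
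\[
 V_A=\operatorname{span}\{v_i:i\in A\},\qquad
 \delta(A)=|A|-\dim V_A,\qquad
 h(A)=V_A\cap R.
\]
We call $h(A)$ the \emph{trace} of $A$. Note that $\delta(S)\leq\delta(A)$ whenever $S\subseteq A$. An $r$-set $A$ is \emph{regular} if $V_A+R=V$ and $\delta(A)\leq b$. In this case, $\dim h(A)=t-\delta(A)$.

Let $\mathcal Z$ be the set of subspaces of $R$ of dimension at most $t$, and give each $Z\in\mathcal Z$ the \emph{weight} $\omega(Z)=2^{7b(t-\dim Z)}$. Thus $\omega(h(A))=2^{7b\delta(A)}$ for every regular set $A$.

A \emph{pattern} is a subset of $\mathcal Z$ of the form $\{h(S\cup X):X\in\binom Ts\}$, where $a\leq s\leq b$, the sets $S,T\subseteq[n]$ are disjoint and have sizes $r-s$ and $t$, and all the sets $S\cup X$ are regular. Here we allow every choice of $v_1,\ldots,v_n$, so the collection of patterns does not depend on the vectors.

\begin{claim}\label{claim:few}
There are at most $e^{42bt}$ patterns.
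\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:few}]
Consider a pattern given by $s$, $S$ and $T=\{x_1,\ldots,x_t\}$, and let
\[
 K=\Bigl\{(y,z)\in\F_2^t\times R:\ z+\sum_{i=1}^ty_iv_{x_i}\in V_S\Bigr\}.
\]
A vector $z\in R$ belongs to $h(S\cup X)$ if and only if $(y,z)\in K$ for some $y$ supported on $\{i:x_i\in X\}$. Hence $s$ and $K$ determine the pattern. The space $\F_2^t\times R$ has dimension $2t+8b\leq6t$, and the codimension of $K$ in it is at most
\[
 \dim(V/V_S)=8b+s+\delta(S)\leq10b.
\]
So $K$ is the kernel of one of at most $2^{60bt}$ linear maps from $\F_2^t\times R$ to $\F_2^{10b}$. The number of patterns is therefore at most $b\,2^{60bt}\leq e^{42bt}$.
\end{proof}

\begin{claim}\label{claim:heavy}
Every pattern has total weight at least $\frac12\binom ta$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:heavy}]
Consider a pattern given by $s$, $S$ and $T$. Let $U=V/V_S$, let $F$ be the image of $R$ in $U$, and let $u_x$ be the image of $v_x$ for $x\in T$. Regularity gives $U_X+F=U$ for all $X\in\binom Ts$, and $2s\leq t\leq s^4$, so Lemma~\ref{lemma:traces} applies.

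Since $V_S\subseteq V_{S\cup X}$, we have $V_{S\cup X}\cap(R+V_S)=h(S\cup X)+V_S$. In other words, $U_X\cap F$ is the image of $h(S\cup X)$ in $U$. Thus different members of $\mathcal Y$ come from different traces. Moreover, by~\eqref{eq:j},
\[
 \delta(S\cup X)=\delta(S)+s-\dim U_X\geq j(U_X\cap F).
\]
The total weight of the pattern is therefore at least $\sum_{Y\in\mathcal Y}2^{7sj(Y)}\geq\frac12\binom ts\geq\frac12\binom ta$.
\end{proof}

Now choose $v_1,\ldots,v_n$ independently and uniformly from $V$. For $Z\in\mathcal Z$, let $\mu(Z)$ be the probability that a fixed $r$-set $A$ is regular and has trace $Z$. This does not depend on $A$.

\begin{claim}\label{claim:rare}
We have $\sum_{Z\in\mathcal Z}\mu(Z)\omega(Z)\leq2$, and $A$ fails to be regular with probability at most $2\binom ta^{-1}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:rare}]
If $\delta(A)\geq j$, then the vectors of $A$ satisfy $j$ linearly independent linear relations. There are at most $2^{rj}$ choices for these relations, and each choice is satisfied with probability $2^{-(r+8b)j}$. Hence $\Pr(\delta(A)\geq j)\leq2^{-8bj}$, and
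\[
 \sum_{Z\in\mathcal Z}\mu(Z)\omega(Z)\leq\sum_{j\geq0}2^{-8bj}2^{7bj}\leq2.
\]
Since $t\leq a^4\leq2^{4a}$, we also get $\Pr(\delta(A)>b)\leq2^{-8b^2}\leq t^{-a}\leq\binom ta^{-1}$. Finally, if $V_A+R\neq V$, then the vectors of $A$ lie in one of the $2^{r-t}-1$ hyperplanes containing $R$. This happens with probability at most $2^{r-t}2^{-r}\leq\binom ta^{-1}$.
\end{proof}

Let $p=90\,bt\binom ta^{-1}$. Form $\mathcal B\subseteq\mathcal Z$ by including each $Z$ independently with probability $\min\{1,p\,\omega(Z)\}$. By Claim~\ref{claim:heavy}, $\mathcal B$ misses a given pattern $\mathcal P$ with probability at most $\prod_{Z\in\mathcal P}e^{-p\omega(Z)}\leq e^{-45bt}$. By Claim~\ref{claim:few}, it meets all patterns with probability larger than $1/2$. By Claim~\ref{claim:rare}, the expectation of $\sum_{Z\in\mathcal B}\mu(Z)$ is at most $2p$. Using Markov's inequality, we can therefore fix a set $\mathcal B$ that meets every pattern and satisfies $\sum_{Z\in\mathcal B}\mu(Z)\leq4p$.

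Let $\N$ consist of the $r$-sets that are not regular and the regular $r$-sets whose trace lies in $\mathcal B$. Consider a copy of $\D_r(s,t)$ with $a\leq s\leq b$. Either one of its edges is not regular, or the traces of its edges form a pattern. In both cases, one of its edges lies in $\N$. This holds for every choice of the vectors. The expected density of $\N$ is at most $4p+2\binom ta^{-1}\leq400\,bt\binom ta^{-1}$, so some choice of the vectors gives the required family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{lemma:symmetry}, we may assume that $t\geq2s$, so that $m=s$. The lower bound is then~\eqref{eq:decaen}. For the upper bound, we first note that there is an absolute constant $C_0$ with
\begin{equation}\label{eq:middle}
 \tau(s,t)\leq C_0st\binom ts^{-1}\qquad\text{whenever }2s\leq t\leq s^4.
\end{equation}
Indeed, for $s\geq s_0$ this is Proposition~\ref{proposition:construction} with $a=b=s$, and only finitely many pairs $(s,t)$ remain.

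Suppose now that $t>s^4$. Let $q$ be the largest power of two with $q\leq t/(2s^2)$, and let $t_0=\lceil t/(q+1)\rceil$. Then $q\geq2$ and $q>t/(4s^2)>s/2$. We also have $t>(t_0-1)(q+1)$ and
\[
 2s\leq s^2\leq t_0\leq4s^2\leq s^4.
\]
In particular, $s!\binom{t_0}s\geq t_0^s\bigl(1-\binom s2/t_0\bigr)\geq t_0^s/2$. Lemma~\ref{lemma:scaling} and~\eqref{eq:middle} now give
\[
 \tau(s,t)\leq\frac2{q^{s-1}}\cdot\frac{2C_0s\cdot s!}{t_0^{s-1}}
 \leq4C_0\left(1+\frac1q\right)^{s-1}\frac{s\cdot s!}{t^{s-1}}
 \leq4e^2C_0\,st\binom ts^{-1}.\qedhere
\]
\end{proof}

\subsection{Proof of \texorpdfstring{Theorem~\ref{theorem:constant}}{Theorem 3}}\label{section:constant}

\begin{proof}[Proof of Theorem~\ref{theorem:constant}]
Fix $t_0\geq s$. For large $t$, let $q$ be the largest prime with $(t_0-1)(q+1)<t$. The prime number theorem gives $q=(1+o(1))t/(t_0-1)$, so by Lemma~\ref{lemma:scaling},
\[
 \limsup_{t\to\infty}t^{s-1}\tau(s,t)\leq(t_0-1)^{s-1}\tau(s,t_0).
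\]
The infimum of the right-hand side over $t_0$ is at most $\liminf_{t\to\infty}t^{s-1}\tau(s,t)$. Hence the limit exists and equals this infimum. The bounds $(s-1)!\leq c_s\leq Cs\cdot s!$ follow by letting $t\to\infty$ in Theorem~\ref{main}.

Finally, let $s\geq7$ and $q=\min\{s,9\}$, which is a prime power. Lemmas~\ref{lemma:symmetry} and~\ref{lemma:scaling} give $\tau(s,s+2)=\tau(2,s+2)\leq1/(q-1)$. Taking $t=s+2$ in the infimum, we obtain
\[
 \frac{c_s}{(s-1)^{s-1}}\leq\frac1{q-1}\left(\frac{s+1}{s-1}\right)^{s-1}<1.
\]
The last inequality follows from $(4/3)^6<6$ for $s=7$, from $(9/7)^7<7$ for $s=8$, and from $e^2<8$ for $s\geq9$.
\end{proof}

\subsection{An application to hypercubes}\label{section:cube}

Following Ellis, Ivan and Leader~\cite{EIL}, we place covers in an arithmetic progression of layers.

\begin{proof}[Proof of Theorem~\ref{theorem:cube}]
We may assume that $d$ is large. Let $L=\lfloor\sqrt d\rfloor$, $b=\lfloor d/2\rfloor$ and $a=b-L+1$. Then $s_0\leq a\leq b$, $2b\leq d\leq a^4$ and $\binom da=\Omega(2^d/\sqrt d)$. For $d\leq r\leq n$, let $\N_r\subseteq\binom{[n]}r$ be the family given by Proposition~\ref{proposition:construction} with $t=d$. For $r<d$, let $\N_r=\binom{[n]}r$. By averaging, there is a residue $i$ modulo $L$ such that the union $\N$ of the families $\N_r$ with $r\equiv i\pmod L$ satisfies
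\[
 |\N|\leq\frac{400\,bd}{L\binom da}\,2^n+O_d(n^d).
\]
Consider a subcube $\{S\cup X:X\subseteq T\}$ with $|T|=d$. There is an integer $s$ with $a\leq s\leq b$ such that $r=|S|+s\equiv i\pmod L$. The $r$-sets in the subcube form a copy of $\D_r(s,d)$, so one of them lies in $\N_r\subseteq\N$. Letting $n\to\infty$ gives $\gamma_d=O(d^22^{-d})$.

At most $n|\N|$ of the $n2^{n-1}$ edges of $Q_n$ have an endpoint in $\N$, and these include an edge of every $d$-dimensional subcube. Thus $\rho_d=O(d^22^{-d})$. The two limits follow from the lower bounds given in the introduction.
\end{proof}

\section{Concluding remarks}\label{section:remarks}

Our results determine the exponential behaviour of $\tau(s,t)$, $c_s/s!$, $\gamma_d$ and $\rho_d$. They do not determine the polynomial factors, and we have not tried to optimise the absolute constants.

\paragraph{Daisies.}
The factor $mt$ in Theorem~\ref{main} comes from the number of patterns in Claim~\ref{claim:few}, and we do not know whether it can be reduced. However, the lower bound in Theorem~\ref{main} is not sharp up to an absolute constant. This follows from an argument used for the hypercube in~\cite{AKS}. For any distinct $x,y\in[t+2]$, an $(s,t)$-cover in $\binom{[t+2]}{s+1}$ has a member containing $x$ but not $y$. It therefore has at least $\log_2(t+2)$ members, and so
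\[
 \tau(s,2s)\geq\frac{\log_2(2s+2)}{4}\binom{2s}s^{-1}.
\]

\paragraph{The leading constant.}
We know that $c_2=1$, but the value of $c_s$ remains open for every $s\geq3$. Tur\'an's conjecture that $\pi(K_t^{(3)})=1-4/(t-1)^2$ would imply $c_3=4$, so the upper bound in~\eqref{eq:old} is probably sharp for $s=3$. By Theorem~\ref{theorem:constant}, it is not sharp for any $s\geq7$, which leaves $s\in\{4,5,6\}$. More generally, one may ask whether the stem matters at all to first order, that is, whether $\tau(s,t)=(1+o(1))(1-\pi(K_t^{(s)}))$ for fixed $s$ as $t\to\infty$.

\paragraph{Hypercubes.}
The quantity $2^d\gamma_d$ now lies between $\Omega(\log d)$ and $O(d^2)$. It would be interesting to decide whether it grows at least as fast as a positive power of $d$.

\begin{thebibliography}{99}

\bibitem{Alon} N.~Alon. Erasure list-decodable codes and Tur\'an hypercube problems. \emph{Finite Fields Appl.} 100 (2024), 102513.

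\bibitem{AKS} N.~Alon, A.~Krech and T.~Szab\'o. Tur\'an's theorem in the hypercube. \emph{SIAM J. Discrete Math.} 21 (2007), 66--72.

\bibitem{BLM} B.~Bollob\'as, I.~Leader and C.~Malvenuto. Daisies and other Tur\'an problems. \emph{Combin. Probab. Comput.} 20 (2011), 743--747.

\bibitem{dC} D.~de~Caen. Extension of a theorem of Moon and Moser on complete subgraphs. \emph{Ars Combin.} 16 (1983), 5--10.

\bibitem{EIL} D.~Ellis, M.-R.~Ivan and I.~Leader. Tur\'an densities for daisies and hypercubes. \emph{Bull. Lond. Math. Soc.} 56 (2024), 3838--3853.

\bibitem{Feng} Z.~Feng. An improved asymptotic lower bound for the Tur\'an densities of daisies. arXiv:2611.38695, 2026.

\bibitem{FR} P.~Frankl and V.~R\"odl. Lower bounds for Tur\'an's problem. \emph{Graphs Combin.} 1 (1985), 213--216.

\bibitem{LP} X.~Liu and O.~Pikhurko. A note on the minimum size of Tur\'an systems. arXiv:2501.15457, 2025.

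\bibitem{Pej} M.~Peji\'c. A note on Tur\'an densities of daisies and hypergraph products. arXiv:2611.25244, 2026. Also listed as \emph{On Tur\'an problems for hypercubes, daisies and hypergraph products}; we refer to the version with the first title.

\bibitem{PYZ} O.~Pikhurko, J.~Yang and X.~Zhu. Tur\'an densities of hypergraph augmentations. arXiv:2610.11757, 2026.

\bibitem{Sid} A.~Sidorenko. Upper bounds for Tur\'an numbers. \emph{J. Combin. Theory Ser. A} 77 (1997), 134--147.

\end{thebibliography}

\end{document}
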